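# Exact minimax Bayesian estimation of Gaussian mixtures with an arbitrary number of components

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper concerns the recovery of the mixing distribution of a univariate Gaussian location mixture with $k$ components, when $k$ is not known and may depend on the sample size $n$ in any way. In the first-order Wasserstein distance, Ohn and Lin obtained the posterior contraction rate $k^{3/2}(\log^2 n/n)^{1/(4k-2)}$ with a prior tuned to $n$. For known $k$, the estimator of Wu and Yang attains $k^{3/2}n^{-1/(4k-2)}$. We show that the minimax rate is $k^{-1/2}n^{-1/(4k-2)}$, with constants free of $k$, until it saturates at $\log\log n/\log n$. We then prove that an ordinary Dirichlet process prior with fixed hyperparameters attains this rate for all $k$ simultaneously, with no logarithmic loss. This disproves a conjecture of Ohn and Lin. Under separation, the same posterior attains the exact local minimax rates, including $n^{-1/2}$ at every fixed finite mixture.

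## 1. Introduction

The mixing distribution of a finite mixture records the subpopulations behind a heterogeneous sample, and it is much harder to estimate than the density. In practice the number of components is unknown, and the components may overlap or carry very little weight. We ask whether one standard Bayesian procedure can be rate optimal in all these situations.

The study of rates goes back to Chen [3]. Heinrich and Kahn [8] showed that for fixed $k$ the minimax rate in the Wasserstein distance $W_1$ is $n^{-1/(4k-2)}$. Near a given distribution with $k_0$ atoms it improves to $n^{-1/(4(k-k_0)+2)}$. Wu and Yang [18] let $k$ grow and proved the upper bound $k^{3/2}n^{-1/(4k-2)}$ for Gaussian mixtures with known $k$. They also found the minimax rate $\log\log n/\log n$ for unrestricted $k$. To our knowledge, the correct dependence on $k$ between these extremes has not been determined.

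On the Bayesian side, Nguyen [14] and Guha, Ho and Nguyen [6] treated a fixed true distribution. The uniform result closest to ours is the main theorem of Ohn and Lin [15, Theorem 2.2], which gives the rate
$$
k^{3/2}(\log^2 n/n)^{1/(4k-2)}. \tag{1.1}
$$
It assumes a known bound $k\le\bar k_n\lesssim\log n/\log\log n$ and a prior that charges each additional component a factor $e^{-A\bar k_n\log n}$. For the Dirichlet process (DP) prior they proved the rate $\log\log n/\log n$. They conjectured that the DP posterior does no better when $k\ll\log n/\log\log n$.

Recently, Ascolani [1] proved that the DP posterior contracts at rate $n^{-1/2+\delta}$, for every $\delta>0$, at a *fixed* finite mixture. His result covers general smooth location kernels in any dimension, but it is not uniform in the truth. Pointwise results for the nonparametric maximum likelihood estimator are given in [19]. A uniform bound for the DP can be read off from the density estimation rate of [5] and the moment comparison results of [18], but its exponent is the suboptimal $1/(4k)$.

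Our contributions are as follows.

1. We prove that the DP posterior contracts uniformly at the rate $k^{-1/2}n^{-1/(4k-2)}$, up to saturation at $\log\log n/\log n$ (Theorem 2.1). Before saturation this improves (1.1) by the factor $k^2(\log n)^{1/(2k-1)}$ and the bound of [18] by the factor $k^2$. The prior depends on neither $n$ nor $k$.
2. We obtain the exact local minimax rates for the same posterior (Theorem 2.2). For fixed $k$ this removes the logarithm from the rate in [15, Theorem 2.3]. In our model it also removes the factor $n^\delta$ from [1].
3. We show that the rate in item 1 is the minimax rate jointly in $n$ and $k$ (Theorem 2.3). This rests on an inverse inequality with sharp dependence on $k$ (Theorem 2.4).
4. We show that the factor $k^2$ is also gained for the priors of Ohn and Lin (Proposition 3.1).

Several ideas in the proofs come from earlier work. Polynomial interpolation for comparing mixing distributions is taken from [18], and smoothing of the Lipschitz test function appears in [11] and [2]. Comparing the prior mass of overfitted configurations with a lower bound on the evidence is the strategy of [16], [7] and [1]. Our main new step is to make this comparison in *moment coordinates* for $k$ atoms of the gamma process. In these coordinates the prior density is essentially a power of a Hankel determinant. The determinant cancels between the upper and lower bounds, which makes the comparison uniform even when true atoms collide.

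Section 2 states the main results, and Section 3 treats sample size dependent priors. All proofs are in Appendix A.

## 2. Main results

### 2.1. Notations

Fix $L>0$ and let $\Theta=[-L,L]$. Let $\mathcal P$ be the set of probability measures on $\Theta$, and $\mathcal M_k$ the subset of those with at most $k$ atoms. We put $\mathcal M_\infty=\mathcal P$. We write $\mu(f)=\int f\,d\mu$, so that $\mu(1)$ is the total mass of $\mu$. The letters $c$ and $C$ denote positive constants that may change from line to line. They depend only on $L$ and the prior, and never on $n$, $k$ or the true distribution.

### 2.2. Gaussian location mixtures

Let $\phi$ be the standard normal density, and put $p_\nu(x)=\int\phi(x-\theta)\,\nu(d\theta)$. The observations $X_{1:n}$ are i.i.d. with density $p_{\nu^\star}$, and $\mathbb E_{\nu^\star}$ is the corresponding expectation. We use the distances
$$
W_1(\nu,\nu')=\sup_{f\ 1\text{-Lipschitz}}(\nu-\nu')(f),\qquad \mathsf H(\nu,\nu')=\|\sqrt{p_\nu}-\sqrt{p_{\nu'}}\|_2 .
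$$
Let $k_n$ be the largest integer $k$ with $k^{2k-1}\le n$, so that $k_n\sim\log n/(2\log\log n)$. Define
$$
\epsilon_{n,k}=k^{-1/2}n^{-1/(4k-2)}\quad(k\le k_n),\qquad \epsilon_{n,k}=\epsilon_{n,k_n}\quad(k_n<k\le\infty).
$$
The definition of $k_n$ gives $\epsilon_{n,k}\le1/k$ for $k\le k_n$, and $\epsilon_{n,k_n}\asymp1/k_n$.

### 2.3. Prior distribution

**Assumption D.** The prior $\Pi$ is the Dirichlet process $\mathrm{DP}(\alpha,G)$. Here $\alpha>0$ is fixed, and $G$ is a fixed distribution on $\Theta$ whose density $g$ is bounded above and away from zero.

### 2.4. Posterior concentration

**Theorem 2.1.** *Under Assumption D there are positive constants $M_0,c,n_0$ such that, for all $n\ge n_0$, $1\le k\le\infty$ and $M>M_0$,*
$$
\sup_{\nu^\star\in\mathcal M_k}\mathbb E_{\nu^\star}\Pi\big(W_1(\nu,\nu^\star)>M\epsilon_{n,k}\mid X_{1:n}\big)\le (M_0/M)^{k/6}+e^{-c\sqrt{\log n}} .
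$$

The right side tends to zero uniformly in $k$ whenever $M=M_n\to\infty$. If $k\to\infty$, a fixed $M$ suffices. For fixed $k$, no procedure can make the left side vanish with a fixed $M$; see the end of Section A.3.

Faster rates hold under the separation condition of [18] and [15]. Let $\mathcal M_{k,k_0,\gamma,\omega}$ consist of the distributions $\sum_{i=1}^kw_i\delta_{\theta_i}\in\mathcal M_k$ whose indices can be split into $k_0$ blocks such that each block has total weight at least $\omega$, and atoms from different blocks are at least $\gamma$ apart.

**Theorem 2.2.** *Fix $1\le k_0\le k<\infty$ and $\gamma,\omega>0$. Under Assumption D, for every sequence $M_n\to\infty$,*
$$
\sup_{\nu^\star\in\mathcal M_{k,k_0,\gamma,\omega}}\mathbb E_{\nu^\star}\Pi\Big(W_1(\nu,\nu^\star)>M_n\,n^{-\frac1{4(k-k_0)+2}}\;\Big|\;X_{1:n}\Big)\to0 .
$$

A small $W_1$-neighborhood in $\mathcal M_k$ of a distribution with exactly $k_0$ atoms lies in such a class: cut at the widest gap between consecutive clusters. Thus Theorem 2.2 matches the local lower bound of [8, Theorem 3.2]. Taking $k_0=k$ gives the rate $n^{-1/2}$ at every fixed finite mixture.

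These results concern the mixing distribution. They do not conflict with the inconsistency of the DP posterior for the number of components [13].

### 2.5. The minimax rate for mixtures of any order

The rate of Theorem 2.1 cannot be improved in any regime, even if $k$ is known.

**Theorem 2.3.** *There are positive constants $c,C,n_0$ depending only on $L$ such that, for all $n\ge n_0$ and $1\le k\le\infty$,*
$$
c\,\epsilon_{n,k}\le\inf_{\hat\nu}\sup_{\nu^\star\in\mathcal M_k}\mathbb E_{\nu^\star}W_1(\hat\nu,\nu^\star)\le C\epsilon_{n,k}.
$$

The lower bound is a moment matching argument as in [8, 18], with the dependence on $k$ tracked. The new part is the upper bound, which comes from the moment version of the following inequality.

**Theorem 2.4.** *For every finite $k$ and all $\nu,\nu'\in\mathcal M_k$,*
$$
W_1(\nu,\nu')\le C\max_{1\le j\le2k-1}j^{-1/2}\,\mathsf H(\nu,\nu')^{1/j}.
$$
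*In particular, $W_1(\nu,\nu')\le Ck^{-1/2}\mathsf H(\nu,\nu')^{1/(2k-1)}$ whenever $\mathsf H(\nu,\nu')\le e^{-k}$.*

## 3. Sample size dependent priors

**Proposition 3.1.** *Let $k\le\bar k_n\lesssim\log n/\log\log n$. Suppose that a sequence of priors on $\mathcal P$ satisfies, uniformly over $\nu^\star\in\mathcal M_k$,*
$$
\mathbb E_{\nu^\star}\Pi(\mathcal M_k\mid X_{1:n})\to1,\qquad \Pi\big(\mathsf H^2(\nu,\nu^\star)\le\log n/n\big)\ge e^{-Ck\bar k_n\log n}.
$$
*Then, for some constant $M$,*
$$
\sup_{\nu^\star\in\mathcal M_k}\mathbb E_{\nu^\star}\Pi\Big(W_1(\nu,\nu^\star)>Mk^{-1/2}(\bar k_n\log n/n)^{1/(4k-2)}\;\Big|\;X_{1:n}\Big)\to0 .
$$

For priors satisfying Assumption P of [15], the first hypothesis is Theorem 2.1 of that paper. The second follows from the prior mass bound in its proof together with their condition (P1). So (1.1) improves by a factor of at least $k^2$ under its original assumptions.

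## Appendix A. Proofs

Throughout, $n$ is large, $h=n^{-1/2}$ and $\ell=\log^2n$. Given a center $x_0\in\Theta$, define
$$
u_j(\mu)=\frac{\mu((\theta-x_0)^j)}{\sqrt{j!}},\qquad \mathsf d_r(\nu,\nu')^2=\sum_{j=1}^ru_j(\nu-\nu')^2,\qquad \Psi_r=\max_{1\le j\le r}j^{-1/2}\mathsf d_j^{1/j},
$$
with $\Psi_0=0$. For a polynomial $q$, let $\|q\|$ be the sum of the absolute values of its coefficients in powers of $\theta-x_0$. This norm is submultiplicative. Call $q$ *admissible* if it is monic and all its roots lie in $\Theta$; then $\|q\|\le(1+2L)^{\deg q}$. Clearly
$$
|(\nu-\nu')(q)|\le\sqrt{j!}\,\|q\|\,\mathsf d_j(\nu,\nu')\qquad(\deg q\le j). \tag{A.1}
$$
Since $s/j\le e^{(s-j)/j}$, we also have, for $1\le j\le s$ and $x,\rho>0$,
$$
j^{-1/2}(x\rho^s)^{1/j}\le s^{-1/2}\rho\,\{x(\sqrt e\rho)^{s-j}\}^{1/j}. \tag{A.2}
$$

### A.1. Moments and the Hellinger distance

Part (a) of the next lemma is due to [9]. We include a short proof.

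**Lemma A.1.** *Let $\nu,\nu'\in\mathcal P$. Let $x_0$ be the mean of $\nu'$ and $D$ the diameter of its support. Then*

*(a) $\chi^2(p_\nu\|p_{\nu'})\le C\mathsf H^2$; (b) $\mathsf H\le C\mathsf d_\infty$; (c) $\mathsf d_r\le Ce^{D\sqrt r}\,\mathsf H$ for all $r\ge1$.*

*In particular $\mathsf d_r\le C^r\mathsf H$, and $\Psi_r\le C\max_{j\le r}j^{-1/2}\mathsf H^{1/j}$.*

*Proof.* (a) Every mixture density $p$ satisfies $|(\log p)'(x)+x|\le L$. So $F=p_\nu/p_{\nu'}$ has a $2L$-Lipschitz logarithm, and $F(0)\le e^{L^2/2}$. Choose $A\ge4e^{2L}$, depending only on $L$, such that $F<A$ on $[-5L-1,5L+1]$. Let $(x_-,x_+)$ be the largest interval around $0$ on which $F<A$. There $(F-1)^2\le4A(\sqrt F-1)^2$.

Suppose $x_+<\infty$. On $[x_+-1,x_+]$ we have $F\ge4$ and $p_{\nu'}\ge p_{\nu'}(x_+)$, so $\mathsf H^2\ge p_{\nu'}(x_+)$. Hence
$$
\int_{x_+}^\infty(F-1)^2p_{\nu'}\le A^2p_{\nu'}(x_+)\int_0^\infty e^{4Lt-(4L+1)t}\,dt\le A^2\mathsf H^2 .
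$$
The left tail is treated in the same way.

(b) Translate so that $x_0=0$. Jensen's inequality gives $p_{\nu'}\ge e^{-L^2/2}\phi$. Let $e_j$ be the orthonormal Hermite polynomials in $L^2(\phi)$, so that $\int e_jp_\nu=u_j(\nu)$. Then
$$
\mathsf H^2\le\chi^2\le e^{L^2/2}\int(p_\nu-p_{\nu'})^2/\phi=e^{L^2/2}\mathsf d_\infty^2 .
$$

(c) Since $e_j'=\sqrt j\,e_{j-1}$, differentiation has norm $\sqrt r$ on the polynomials of degree at most $r$ in $L^2(\phi)$. By Taylor's formula, translation by $\theta$ has norm at most $e^{|\theta|\sqrt r}$ on this space. For $\psi=\sum_{j\le r}u_j(\nu-\nu')e_j$, the Cauchy–Schwarz inequality gives
$$
\mathsf d_r^2=\int\psi\,(p_\nu-p_{\nu'})\le\Big(\chi^2\int\psi^2p_{\nu'}\Big)^{1/2}\le C\mathsf H\,e^{D\sqrt r}\mathsf d_r.\qquad\square
$$

### A.2. Proof of Theorem 2.4

Let $f$ be 1-Lipschitz on $\mathbb R$ and let $T>0$. Let $f_T$ be the convolution of $f$ with the probability density proportional to $(\sin(Tx/4)/x)^4$. Then $\|f-f_T\|_\infty\le C/T$. The derivative $f_T'$ is bounded by $1$ and has spectrum in $[-T,T]$, so Bernstein's inequality gives $\|f_T^{(j)}\|_\infty\le T^{j-1}$. The divided differences of $f_T$, with repeated nodes allowed, therefore satisfy
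$$
|f_T[y_0,\dots,y_j]|\le T^{j-1}/j!\qquad(j\ge1). \tag{A.3}
$$
For distinct elements $y,y'$ of a multiset $\mathcal Y$ of nodes, recall that
$$
f_T[\mathcal Y]=\frac{f_T[\mathcal Y\setminus y]-f_T[\mathcal Y\setminus y']}{y'-y}. \tag{A.4}
$$
Let $q$ be admissible with roots $\mathcal Y=\{y_0,\dots,y_{r-1}\}$. Put $\pi_j=\prod_{i<j}(\theta-y_i)$ and $\mu=\nu-\nu'$. Newton's interpolation formula gives
$$
\mu(f)\le\frac CT+\sum_{j=1}^{r-1}f_T[y_0,\dots,y_j]\,\mu(\pi_j)+\mu(\mathrm{Rem}),\qquad \mathrm{Rem}(\theta)=f_T[\mathcal Y,\theta]\,q(\theta). \tag{A.5}
$$

To a distribution $\sum_{i=1}^kw_i\delta_{\theta_i}$ we attach
$$
P=\prod_{i=1}^k(\theta-\theta_i),\qquad P_i=\frac{P}{\theta-\theta_i},\qquad \bar P=\max_i|P_i| .
$$

**Lemma A.2.** *Let $\nu,\nu'\in\mathcal P$, and let the center $x_0\in\Theta$ be arbitrary.*

*(a) For every admissible $q$ of degree $r\ge1$,*
$$W_1\le C\Psi_{r-1}+Cr^{-1}\{(\nu+\nu')(|q|)\}^{1/r}.$$

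*(b) If $\nu'=\sum_{i=1}^kw_i\delta_{\theta_i}$ and $Q$ is admissible of degree $k$, then*
$$W_1\le C\Psi_{2k-1}+Ck^{-1}\{\nu(|Q|\bar P)\}^{1/(2k-1)}.$$

*(c) If $\nu'$ has exactly $k\ge2$ atoms and its support has diameter $D$, then*
$$W_1\le C\Psi_{2k-2}+Ck^{-1/2}(\mathsf d_{2k}/D^2)^{1/(2k-2)}.$$

*Proof.* By (A.1), (A.3) and $j!\ge(j/e)^j$, the $j$th term of the sum in (A.5) is at most $T^{-1}(CT\Psi_j)^j$.

(a) Put $\tau=r^{-1}\{(\nu+\nu')(|q|)\}^{1/r}$. Then $|\mu(\mathrm{Rem})|\le T^{-1}(eT\tau)^r$. Take $1/T$ to be a large constant multiple of $\Psi_{r-1}+\tau$, or let $T\to\infty$ if this quantity vanishes. The terms are then dominated by a geometric series, and $\mu(f)\le C/T$.

(b) Take $q=PQ$, so that $\nu'(\mathrm{Rem})=0$. For any $i$, (A.4) gives
$$
\mathrm{Rem}(\theta)=\big(f_T[\mathcal Y\setminus\theta_i,\theta]-f_T[\mathcal Y]\big)\,Q(\theta)P_i(\theta). \tag{A.6}
$$
Thus $|\mathrm{Rem}|\le2T^{2k-2}|Q|\bar P/(2k-1)!$. Choose $T$ as in (a).

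(c) Take $q=P^2$. Both extreme atoms of $\nu'$ are double nodes, so (A.4) can be applied to them twice. We obtain
$$
|f_T[\mathcal Y]|\le\frac2D\,\frac{T^{2k-3}}{(2k-2)!},\qquad |f_T[\mathcal Y,\theta]|\le\frac4{D^2}\,\frac{T^{2k-3}}{(2k-2)!}.
$$
Also $\nu'(\mathrm{Rem})=0$, $\nu(P^2)=\mu(P^2)$ and $D\le2L$. By (A.1), the term $j=2k-1$ and the remainder together contribute at most $T^{-1}(CT/\sqrt k)^{2k-2}\mathsf d_{2k}/D^2$. Choose $T$ as before. $\square$

To prove Theorem 2.4, apply (a) with a polynomial of degree $2k$ that vanishes on both supports, and use Lemma A.1. The second assertion follows from (A.2) with $x=1$, $s=2k-1$ and $\rho=\mathsf H^{1/s}\le e^{-1/2}$. $\square$

### A.3. Proof of Theorem 2.3

*Upper bound.* Take $x_0=0$ and $\kappa=k\wedge k_n$. The statistic $\hat u_j=n^{-1}\sum_ie_j(X_i)$ is unbiased for $u_j(\nu^\star)$. By the translation bound in the proof of Lemma A.1(c), its variance is at most $e^{2Lj}/n$. Put
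$$
S(\nu)=\max_{1\le j\le2\kappa-1}(2e^L)^{-j}|\hat u_j-u_j(\nu)|,
$$
so that $\mathbb E_{\nu^\star}S(\nu^\star)\le h$. Let $\hat\nu$ minimize $S$ over the compact set $\mathcal M_k$. Then $\mathsf d_j(\hat\nu,\nu^\star)\le C^jS(\nu^\star)$ for $j<2\kappa$. Applying (A.2) with $s=2\kappa-1$ and $\rho=h^{1/s}\le k_n^{-1/2}$ yields
$$
\Psi_{2\kappa-1}\le C\epsilon_{n,k}\max\{1,S(\nu^\star)/h\}.
$$
Now use Lemma A.2(a) with $r=2\kappa$. If $k\le k_n$, choose $q$ vanishing on both supports. Otherwise any admissible $q$ makes the second term at most $C/k_n\le C\epsilon_{n,k}$. Taking expectations gives the bound.

*Lower bound.* The classes are nested, so we may assume $k\le k_n$. Let $r=2k-1$ and $\delta=t\epsilon_{n,k}$ with $0<t\le L$. Give weight $2^{1-r}\binom ri$ to the point $\delta(i-r/2)\in\Theta$, for $0\le i\le r$. The even indices define $\nu_0\in\mathcal M_k$ and the odd indices define $\nu_1\in\mathcal M_k$. Their supports are $\delta$ apart, so $W_1(\nu_0,\nu_1)\ge\delta$.

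The signed measure $\mu=\nu_0-\nu_1$ is a multiple of an $r$th finite difference, so $|\mu(f)|\le2^{1-r}\delta^r\sup_\Theta|f^{(r)}|$. For any center in $\Theta$, it follows that $u_j(\mu)=0$ for $j<r$. For $j\ge r$,
$$
u_j(\mu)^2\le4^{1-r}\delta^{2r}r!\binom jr\frac{(2L)^{2(j-r)}}{(j-r)!}\le4(k\delta^2)^r\frac{(8L^2)^{j-r}}{(j-r)!}.
$$
Lemma A.1(b) gives $\mathsf H^2(\nu_0,\nu_1)\le Ct^{2r}/n$. Le Cam's two-point bound with a small constant $t$ completes the proof. $\square$

For fixed $k$, the construction works for every fixed $t$ once $n$ is large, and $n\mathsf H^2$ stays bounded. Taking $t=3M$ proves the remark after Theorem 2.1.

### A.4. A general posterior bound and the proof of Proposition 3.1

From now on, distances are measured from $\nu^\star$ unless stated otherwise. The next lemma uses the square-root argument of Walker [17].

**Lemma A.3.** *Let $\Pi$ be any prior on $\mathcal P$, and let $B=\{\mathsf H\le\delta\}$ have positive prior mass. Suppose $S\subset\bigcup_iS_i$, where each $S_i$ lies in a closed convex set on which $\mathsf H\ge\delta_i\ge0$. Then*
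$$
\mathbb E_{\nu^\star}\Pi(S\mid X_{1:n})\le e^{Cn\delta^2}\Big\{\sum_i\sqrt{\Pi(S_i)/\Pi(B)}\;e^{-n\delta_i^2/2}\Big\}^{2/3}.
$$

*Proof.* Put $\Lambda_m(A)=\int_A\prod_{l\le m}(p_\nu/p_{\nu^\star})(X_l)\,\Pi(d\nu)$. By Jensen's inequality and Lemma A.1(a),
$$
\mathbb E_{\nu^\star}\frac{\Pi(B)}{\Lambda_n(B)}\le\sup_{\nu\in B}\{1+\chi^2(p_{\nu^\star}\|p_\nu)\}^n\le e^{Cn\delta^2}.
$$
If $\Pi(S_i)>0$, then $\Lambda_m(S_i)/\Lambda_{m-1}(S_i)=(p_{\bar\nu}/p_{\nu^\star})(X_m)$, where $\bar\nu$ depends only on $X_{1:m-1}$ and lies in the closed convex hull of $S_i$. The square root of this ratio has conditional mean at most $1-\delta_i^2/2$. Hence
$$
\mathbb E_{\nu^\star}\Lambda_n(S_i)^{1/2}\le\Pi(S_i)^{1/2}e^{-n\delta_i^2/2}.
$$
Finally, $\Pi(S\mid X_{1:n})\le\{\Lambda_n(S)/\Lambda_n(B)\}^{1/3}$. By Hölder's inequality, its mean is at most $\{\mathbb E_{\nu^\star}\Lambda_n(S)^{1/2}\}^{2/3}\{\mathbb E_{\nu^\star}\Lambda_n(B)^{-1}\}^{1/3}$. $\square$

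*Proof of Proposition 3.1.* We have $\mathsf H^2(\nu,\nu')\le\|p_\nu-p_{\nu'}\|_1\le W_1(\nu,\nu')$. Discretizing atoms and weights therefore covers $\mathcal M_k$ by $e^{Ck\log n}$ closed Hellinger balls of radius $h$, and these balls are convex. Lemma A.3 and the two hypotheses show that the posterior concentrates on
$$
\mathcal M_k\cap\{\mathsf H^2\le Ck\bar k_n\log n/n\}.
$$
On this set $\mathsf H\le e^{-k}$ for large $n$. Apply Theorem 2.4, noting that $(Ck)^{1/(4k-2)}$ is bounded. $\square$

Assumption D is in force for the rest of the paper. Let $\xi$ be the gamma process on $\Theta$: its weights and locations form a Poisson process with intensity $\alpha w^{-1}e^{-w}\,dw\,G(d\theta)$. Then $\nu=\xi/\xi(1)$ has law $\Pi$ and is independent of $\xi(1)\sim\mathrm{Gamma}(\alpha,1)$ [4]. For $f\ge0$,
$$
\mathbb Ee^{-\xi(f)}=\exp\Big(-\alpha\int\log(1+f)\,dG\Big). \tag{A.7}
$$
We need a uniform version of the density estimation rate of [5].

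**Lemma A.4.** *For all large $n$ and all $\nu^\star\in\mathcal P$, $\ \mathbb E_{\nu^\star}\Pi(\mathsf H>\ell h\mid X_{1:n})\le1/n$.*

*Proof.* Let $r=\lceil\log n\rceil$. For any two elements of $\mathcal P$, the terms $j>r$ contribute at most $4\sum_{j>r}(2L)^{2j}/j!\le1/n$ to $\mathsf d_\infty^2$. By Lemma A.1(b), there is thus a constant $A$ such that two distributions are within Hellinger distance $Ch$ whenever their first $r$ raw moments differ by at most $n^{-A}$. Cubes in moment space then cover $\mathcal P$ by $e^{C\log^2n}$ closed convex sets of Hellinger diameter at most $Ch$.

By Carathéodory's theorem, some $\nu'\in\mathcal M_{r+1}$ has the same first $r$ moments as $\nu^\star$. Divide $\Theta$ into $\lceil n^{A'}\rceil$ equal intervals. Let $I_1,\dots,I_m$ be those charged by $\nu'$, and $I_0$ the union of the others. The variables $\xi(I_i)$ are independent and gamma distributed, with shapes in $[cn^{-A'},\alpha]$. So each event
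$$
\nu'(I_i)\le\xi(I_i)\le\nu'(I_i)+n^{-A'}
$$
has probability at least $n^{-C}$. On their intersection, $W_1(\nu,\nu')\le Crn^{-A'}$. For a large constant $A'$, the first $r$ moments of $\nu$ are then within $n^{-A}$ of those of $\nu^\star$. Hence $\Pi(\mathsf H\le Ch)\ge e^{-C\log^2n}$, and Lemma A.3 gives the bound $e^{C\log^2n-c\ell^2}\le1/n$. $\square$

### A.5. Prior mass near a finite mixture

#### A.5.1. Setting

In this subsection $k\le a\sqrt{\log n}$, where $a\in(0,1)$ is a small constant. Put
$$
\rho=h^{1/(2k-1)},\qquad\sigma=\rho^{1/3},\qquad b=k!\,h .
$$
We have $\rho\le\min\{e^{-k/(4a^2)},e^{-\sqrt{\log n}/4}\}$. So for any given $C$, if $a$ is small and $n$ is large,
$$
C^k(\log n)^C\le\rho^{-1/100}. \tag{A.8}
$$
We use (A.8) for finitely many constants, none of which depends on $a$, and we fix $a$ accordingly. Note that $h\le b\le(k\rho)^k\le1$.

Write $\nu^\star=\sum_{i=1}^kw_i\delta_{\theta_i}$ with $\theta_1\le\dots\le\theta_k$. Let $P,P_i,\bar P$ be attached to $\nu^\star$, and put $D=\theta_k-\theta_1$. We take $x_0$ to be the mean of $\nu^\star$ and translate so that $x_0=0$. Then $\Theta\subset[-2L,2L]$, and we denote its midpoint by $\bar\theta$.

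Call $\nu^\star$ *resolved* if
$$
w_iP_i(\theta_i)^2\ge b/\rho\qquad\text{for all }i .
$$
This always holds when $k=1$. **In the rest of Section A.5, $\nu^\star$ is resolved.** Its atoms are then distinct, so each polynomial of degree less than $k$ can be written as $q=\sum_ic_iP_i$, and
$$
\nu^\star(q^2)=\sum_ic_i^2w_iP_i(\theta_i)^2\ge\frac b\rho\sum_ic_i^2\ge C^{-k}\frac b\rho\|q\|^2 . \tag{A.9}
$$

For $z\ge1$, let $\mathcal G_z$ be the closed set of $\nu\in\mathcal P$ such that $\mathsf d_{2k}\le z\sqrt k\,h$ and some admissible $Q$ of degree $k$ satisfies
$$
\|Q-P\|\le\sigma,\qquad\nu(|Q|\bar P)\le3zb .
$$
Our aim is to show that the posterior concentrates on $\mathcal G_z$.

#### A.5.2. Moment coordinates

For a finite measure $\eta$, let $\Delta(\eta)=\det\big(\eta(\theta^{i+j})\big)_{0\le i,j<k}$. If $\eta=\sum_{i=1}^ka_i\delta_{t_i}$ with $a_i>0$ and $t_1<\dots<t_k$, then
$$
\Delta(\eta)=\prod_ia_i\prod_{i<j}(t_j-t_i)^2 .
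$$
The map from $(a_i,t_i)_{i\le k}$ to $\mathbf m=(\eta(1),\dots,\eta(\theta^{2k-1}))$ is injective. Its Jacobian is the confluent Vandermonde determinant $\prod_ia_i\prod_{i<j}(t_j-t_i)^4$ in absolute value, as in the classical theory of moment spaces [10]. Therefore
$$
\prod_{i=1}^k\frac{da_i\,dt_i}{a_i}=\frac{d\mathbf m}{\Delta(\eta)^2}.
$$

For $v\in\mathbb R^{2k-1}$, let $\mu_v$ be the linear functional on polynomials of degree less than $2k$ with $\mu_v(1)=0$ and $\mu_v(\theta^j)=\sqrt{j!}\,v_j$. Given a finite measure $\zeta$, we parametrize $\eta$ by $(s,v)$ through
$$
\eta+\zeta=s(\nu^\star+\mu_v)\quad\text{on polynomials of degree less than }2k. \tag{A.10}
$$
Then $d\mathbf m=Js^{2k-1}\,ds\,dv$, where $J=\prod_{j<2k}\sqrt{j!}$.

Let $\sum_\eta$ denote the sum over all measures formed by $k$ of the weighted atoms of $\xi$. For measurable $F\ge0$, the multivariate Mecke equation [12, Theorem 4.4] gives
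$$
\mathbb E\sum_\eta F(\eta,\xi-\eta)=\mathbb E\int F(\eta,\zeta)\,\Big\{\alpha^ke^{-\eta(1)}s^{2k-1}\prod_ig(t_i)\Big\}\frac{J\,ds\,dv}{\Delta(\eta)^2}. \tag{A.11}
$$
On the right, $\zeta$ has the law of $\xi$. The integral runs over those $(s,v)$ for which (A.10) has a solution $\eta$ with exactly $k$ atoms, all in $\Theta$. For $1\le s\le2$, the factor in braces lies between $C^{-k}$ and $C^k$. By independence, restricting to the event $1\le\xi(1)\le2$ multiplies all prior probabilities by the same positive constant.

Both prior mass bounds will be expressed through
$$
V=b^\alpha\,\Delta(\nu^\star)^{-2}J\,\mathrm{vol}\{v\in\mathbb R^{2k-1}:|v|\le\sqrt k\,h\}.
$$
The ball contains a cube of side $h$, and $\Delta(\nu^\star)\le C^{k^2}$. Hence $V\ge e^{-C\log^2n}$.

#### A.5.3. The lower bound

**Lemma A.5.** $\Pi(\mathsf H\le C\sqrt k\,h+C^kDh)\ge C^{-k}V$.

*Proof. Step 1: a set of parameters.* Let $t=C_1^{-k}b$ and $\beta=C_2^{-k}$, where first $C_1$ and then $C_2$ are chosen large. There is a vector $v^0$ with $|v^0|\le h$ such that
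$$
\mu_{v^0}(PP_i)=t(\bar\theta-\theta_i)\qquad\text{for all }i .
$$
Indeed, $PP_i=\theta^{2k-1}-(2\sum_j\theta_j-\theta_i)\theta^{2k-2}+\cdots$. So we may set $\mu_{v^0}(\theta^{2k-1})=t(\bar\theta-2\sum_j\theta_j)$, set $\mu_{v^0}(\theta^{2k-2})=-t$ if $k\ge2$, and set all other moments to zero. (If $k=1$, then $\theta_1=0$.) This gives $|v^0|\le Ck^2t/k!\le h$. The shift by $v^0$ will keep the atoms inside $\Theta$.

Let $E$ be the span of the vectors representing the two linear forms $v\mapsto\mu_v(PP_1)$ and $v\mapsto\mu_v(PP_k)$. Let $U$ be the set of $v^0+v'$ such that $|v'|\le\sqrt k\,h$ and the projection of $v'$ on $E$ has length at most $\beta\sqrt k\,h$. Shrinking the ball along $E$ shows that
$$
\mathrm{vol}(U)\ge\beta^2\,\mathrm{vol}\{|v|\le\sqrt k\,h\}.
$$

Suppose now that
$$
1\le s\le2,\qquad v\in U,\qquad\zeta(1)\le\beta b, \tag{A.12}
$$
and put $\mathcal E=\mu_v-\zeta/s$. Then
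$$
|\mathcal E(q)|\le C^kb\|q\|\qquad(\deg q<2k), \tag{A.13}
$$
$$
|\mathcal E(PP_i)-t(\bar\theta-\theta_i)|\le C^k\beta b\le tL/4\qquad(i=1,k). \tag{A.14}
$$

*Step 2: solving (A.10).* Let $\mathcal T=s(\nu^\star+\mathcal E)$. For $\deg q<k$, (A.9) and (A.13) give
$$
|\mathcal E(q^2)|+|\mathcal E(\theta q^2)|\le C^k\rho\,\nu^\star(q^2).
$$
In particular,
$$
\tfrac12\nu^\star(q^2)\le\mathcal T(q^2)\le3\nu^\star(q^2). \tag{A.15}
$$
Thus $\mathcal T$ is positive definite. By Gauss quadrature, it agrees in degrees less than $2k$ with a positive measure $\eta$ that has exactly $k$ real atoms. Each atom equals $\mathcal T(\theta q^2)/\mathcal T(q^2)$, where $q$ is its Lagrange polynomial. So all atoms lie in $[\theta_1-C^k\rho,\ \theta_k+C^k\rho]$.

If $\theta_k\le\bar\theta+L/2$, it follows that no atom lies to the right of $\Theta$. Otherwise (A.14) gives
$$
\mathcal E((\theta_k-\theta)P_k^2)=-\mathcal E(PP_k)\ge tL/4 .
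$$
Write a polynomial of degree less than $k$ as $q=\lambda P_k+q_0$ with $\deg q_0\le k-2$, where $q_0=0$ if $k=1$. Since $P$ vanishes on the support of $\nu^\star$,
$$
\nu^\star((\theta_k-\theta)q^2)=\nu^\star((\theta_k-\theta)q_0^2)\ge\frac{\nu^\star((\theta_k-\theta)^2q_0^2)}{2L}\ge C^{-k}\frac b\rho\|q_0\|^2 .
$$
The last step uses (A.9) and the bound $\|q_0\|\le C^k\|(\theta-\theta_k)q_0\|$, which follows from polynomial division. By (A.13) and (A.8),
$$
\frac{\mathcal T((\theta_k-\theta)q^2)}{sb}\ge C^{-k}\Big(\lambda^2+\frac{\|q_0\|^2}\rho\Big)-C^k\big(|\lambda|\|q_0\|+\|q_0\|^2\big)\ge0 .
$$
So in this case all atoms are at most $\theta_k$. The left endpoint is handled symmetrically, using $i=1$ in (A.14). Hence $\eta$ is supported in $\Theta$ and solves (A.10).

By (A.15), $\Delta(\eta)\le3^k\Delta(\nu^\star)$. Next apply (A.15) and (A.9) to a monic polynomial of degree $k-1$ that vanishes at all but one atom of $\eta$. This shows that every weight of $\eta$ is at least $C^{-k}b/\rho>\zeta(1)$. So $\eta$ consists of the $k$ heaviest atoms of $\eta+\zeta$.

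*Step 3: the higher moments.* Let $\nu=(\eta+\zeta)/s$ and $\mu=\nu-\nu^\star$. Then $\mathsf d_{2k-1}=|v|\le2\sqrt k\,h$. Let $Q$ be the monic polynomial whose roots are the atoms of $\eta$. For $q=P-Q$, which has degree less than $k$,
$$
\eta(P^2)=\eta(q^2)=\eta(Pq)=s\mathcal E(Pq)\le C^kb\|q\|\le C^k\sqrt{b\rho\,\eta(q^2)} .
$$
Thus $\eta(P^2)\le C^kb\rho$, and $\nu(P^2)\le C^kb(\rho+\beta)$.

For $j\ge2k$, expand $\theta^j$ by Newton's formula at the roots of $P^2$, which lie in $[-D,D]$. The divided differences of order $i<2k$ are at most $\binom jiD^{j-i}\le C^jD$ in absolute value. The remainder is at most $C^jP^2$ in absolute value on $\Theta$. With (A.1), this gives
$$
|\mu(\theta^j)|\le C^jb(D+\rho+\beta).
$$
Since $\sum_{j\ge2k}C^{2j}/j!\le C^{4k}e^{C^2}/(k!)^2$, we obtain
$$
\mathsf d_\infty\le2\sqrt k\,h+C^kh(D+\rho+\beta)\le3\sqrt k\,h+C^kDh .
$$
Here $C$ does not depend on $C_2$, so the last inequality holds once $C_2$ is large. By Lemma A.1(b), $\nu$ lies in the Hellinger ball of the statement.

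*Step 4: integration.* Let $F$ be the indicator of (A.12). By Step 2, at most one term of the sum in (A.11) is nonzero, and the domain of integration contains $[1,2]\times U$ whenever $\zeta(1)\le\beta b$. That event has probability at least $c(\beta b)^\alpha$. The bounds on $\mathrm{vol}(U)$ and $\Delta(\eta)$ now give the lemma. $\square$

#### A.5.4. The upper bound

**Lemma A.6.** *For $1\le R\le\rho^{-1/50}$ and $z\ge1$,*
$$
\Pi\big(\mathsf d_{2k}\le R\sqrt k\,h,\ \nu\notin\mathcal G_z\big)\le C^kR^{2k+\alpha}(z^{-1/2}+\rho^{1/4})\,V .
$$

*Proof. Step 1: splitting the gamma process.* Let $\tau(\theta)=\min_i|\theta-\theta_i|$ and $I=\{\theta\in\Theta:\tau(\theta)\le\sigma\}$. Note that $\bar P=|P|/\tau$ outside $I$. Write $\xi=\xi_1+\xi_2+\xi_3$ as a sum of independent parts:

- $\xi_1$ contains the atoms in $I$ with weight greater than $n^{-2}$;
- $\xi_2$ contains the other atoms in $I$;
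- $\xi_3$ contains the atoms outside $I$.

Let $N$ be the number of atoms of $\xi_1$, and put
$$
Y=\xi_3(P^2)/b,\qquad Z=\xi_3(P^2/\tau)/b .
$$
We have $\mathbb Ee^{n^2\xi_2(1)}\le\exp(\alpha\int_0^1(e^x-1)x^{-1}dx)\le e^{2\alpha}$. Therefore $\mathbb P(\xi_2(1)>1/n)\le e^{2\alpha-n}\le\rho^{1/4}V$. It remains to consider the event
$$
\mathcal A=\{1\le\xi(1)\le2,\ \ \mathsf d_{2k}\le R\sqrt k\,h,\ \ \xi_2(1)\le1/n\}.
$$

*Step 2: extracting $k$ atoms.* On $\mathcal A$, (A.1) gives $|(\nu-\nu^\star)(q)|\le C^kRb\|q\|$ for $\deg q\le2k$. In particular $\xi(P^2)\le yb$ with $y=C^kR\ge1$, and so $Y\le y$.

Let $q=\sum_ic_iP_i$. Outside $I$ we have $q^2\le k\sigma^{-2}P^2\sum_ic_i^2$. By (A.9),
$$
\xi_3(q^2)\le ky\rho^{1/3}\nu^\star(q^2),\qquad|(\nu-\nu^\star)(q^2)|+\xi_2(q^2)\le C^kR\rho\,\nu^\star(q^2).
$$
Since $\xi\ge\nu$ on $\mathcal A$, (A.8) yields
$$
\xi_1(q^2)\ge\tfrac12\nu^\star(q^2)\qquad(\deg q<k). \tag{A.16}
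$$
Thus $N\ge k$ and $\Delta(\xi_1)\ge2^{-k}\Delta(\nu^\star)$. By the Cauchy–Binet formula, $\Delta(\xi_1)$ is the sum of $\Delta(\eta)$ over the $\binom Nk\le(k+1)^{N-k}$ choices of $k$ atoms of $\xi_1$. Some choice therefore satisfies
$$
\Delta(\eta)\ge2^{-k}(k+1)^{-(N-k)}\Delta(\nu^\star). \tag{A.17}
$$

*Step 3: on $\mathcal A$, the conditions $R\le z$, $N=k$ and $Z\le z$ imply $\nu\in\mathcal G_z$.* Let $Q$ be the monic polynomial whose roots are the atoms of $\xi_1$, and write $P-Q=\sum_ic_iP_i$. By (A.9) and (A.16),
$$
\frac b{2\rho}\sum_ic_i^2\le\xi_1((P-Q)^2)=\xi_1(P^2)\le yb .
$$
By (A.8), both $\sum_i|c_i|$ and $\|P-Q\|$ are at most $\sigma$. It follows that $|Q|\le2|P|$ outside $I$. Hence $\nu(|Q|\bar P)\le C^k/n+2Zb\le3zb$.

*Step 4: integration.* Put $\zeta=\xi-\eta$ with $\eta$ as in (A.17), and regard $N,Y,Z$ as functions of a measure. Then $N(\zeta)=N(\xi)-k$, while $Y$ and $Z$ are unchanged. Let $F(\eta,\zeta)$ be the indicator that all of the following hold:

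- $1\le s\le2$, $\ |v|\le R\sqrt k\,h$ and $Y(\zeta)\le y$;
- $\Delta(\eta)\ge2^{-k}(k+1)^{-N(\zeta)}\Delta(\nu^\star)$;
- $R>z$, or $N(\zeta)\ge1$, or $Z(\zeta)>z$.

By Steps 2 and 3, $\sum_\eta F(\eta,\xi-\eta)\ge1$ on $\mathcal A\cap\{\nu\notin\mathcal G_z\}$. By (A.11), the probability of this event is at most
$$
C^kR^{2k-1}Vb^{-\alpha}\,\mathbb E\Big[(k+1)^{2N}\,1_{\{Y\le y\}}\big(1_{\{R>z\}}+1_{\{N\ge1\}}+1_{\{Z>z\}}\big)\Big]. \tag{A.18}
$$

*Step 5: the remaining atoms.* The variable $N$ is independent of $(Y,Z)$ and is Poisson with mean $\lambda\le Ck\sigma\log n$. By (A.8),
$$
\mathbb E[(k+1)^{2N}1_{\{N\ge1\}}]\le e^{(k+1)^2\lambda}-1\le\rho^{1/4},\qquad\mathbb E(k+1)^{2N}\le2 .
$$
Next use (A.7), the inequality $\log(1+x)\ge\log x$, and $\int|\log P^2|\,dG\le Ck$. They give
$$
\mathbb Ee^{-Y/y}\le C^k(by)^{\alpha(1-G(I))}\le C^k(by)^\alpha,
$$
where the last step holds because $by\ge h$ and $G(I)\log n\le1$. So $\mathbb P(Y\le y)\le C^k(by)^\alpha$.

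Now tilt the law of $\xi_3$ by the density proportional to $e^{-Y/y}$. By (A.7), the tilted law is that of $\xi_3(d\theta)/\{1+P(\theta)^2/(by)\}$. Under the tilt, $Z$ is therefore stochastically dominated by the untilted variable $y\,\xi(1/\tau)$. For $x>0$, the inequality $\log(1+u)\le\sqrt u$ gives
$$
\mathbb P(\xi(1/\tau)>x)\le2\big(1-\mathbb Ee^{-\xi(1/\tau)/x}\big)\le2\alpha\int(x\tau)^{-1/2}\,dG\le Ckx^{-1/2}.
$$
Consequently,
$$
\mathbb P(Y\le y,\ Z>z)\le e\,\mathbb E[e^{-Y/y}1_{\{Z>z\}}]\le C^k(by)^\alpha(y/z)^{1/2}.
$$
Insert these bounds into (A.18), and use $y=C^kR$ and $1_{\{R>z\}}\le(R/z)^{1/2}$. $\square$

#### A.5.5. From prior to posterior

**Proposition A.7.** *For $z\ge1$,*
$$
\mathbb E_{\nu^\star}\Pi(\mathsf H\le\ell h,\ \nu\notin\mathcal G_z\mid X_{1:n})\le K(z^{-1/6}+\rho^{1/12}),
$$
*where $K$ depends only on $k$, $L$ and the prior. If $D\le\sigma$, one can take $K=C^k$.*

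*Proof.* By Lemma A.1 and (A.8), $\mathsf H\le\ell h$ implies $\mathsf d_{2k}\le\rho^{-1/100}h$. So the set in question is covered by the shells
$$
(R-1)\sqrt k\,h\le\mathsf d_{2k}\le R\sqrt k\,h
$$
with integers $1\le R\le\rho^{-1/50}$. Take a $\frac12$-net of the unit sphere of $\mathbb R^{2k}$ with at most $5^{2k}$ points. The $R$th shell is covered by the closed convex sets
$$
\Big\{\nu:\ \sum_{j\le2k}x_ju_j(\nu-\nu^\star)\ge(R-1)\sqrt k\,h/2\Big\},\qquad x\text{ in the net}.
$$
On each of them, Lemma A.1(c) gives $\mathsf H\ge ce^{-D\sqrt{2k}}(R-1)\sqrt k\,h$.

Apply Lemma A.3, with $B$ the ball of Lemma A.5, and bound the prior mass of each piece by Lemma A.6. The factor $V$ cancels. If $D\le\sigma$, then $C^kD\le1$ and $D\sqrt{2k}\le1$ by (A.8), and the resulting bound is
$$
C^k(z^{-1/2}+\rho^{1/4})^{1/3}\Big\{\sum_{R\ge1}R^{k+\alpha/2}e^{-ck(R-1)^2}\Big\}^{2/3}.
$$
The sum is at most $\big(\sum_RR^{1+\alpha/2}e^{-c(R-1)^2}\big)^k\le C^k$. For general $D\le2L$, the same computation applies with constants that depend on $k$. $\square$

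### A.6. Proof of Theorem 2.1

By Lemma A.4, we may restrict to $\mathsf H\le\ell h$ at a cost of $1/n$. Center the moments at the mean of $\nu^\star$. Put $\kappa=k\wedge k_n$, $\rho=h^{1/(2\kappa-1)}$ and $\epsilon=\epsilon_{n,k}=\rho/\sqrt\kappa$. Since $\rho\le k_n^{-1/2}$, we have $\sqrt e\rho\le(\log n)^{-1/3}$ for large $n$.

**Case 1: $k>a\sqrt{\log n}$.** Apply (A.2) with $x=\ell$ and $s=2\kappa-1$. Its last factor is at most $1$ if $s-j\ge6$, and at most $\ell^{1/\kappa}\le2$ otherwise. Hence $\Psi_{2\kappa-1}\le C\epsilon$.

If $k\ge k_n$, Lemma A.2(a) with any admissible $q$ of degree $2k_n$ gives $W_1\le C\epsilon+C/k_n\le C\epsilon$.

If $k<k_n$, take $q=P^2$ instead. Since $\nu^\star(P^2)=0$, (A.1) gives
$$
W_1\le C\epsilon+Ck^{-1/2}(\ell h)^{1/(2k)}\le C\epsilon\,\rho^{-1/(2k)}\le Ce^{1/(4a^2)}\epsilon .
$$

**Case 2: $k\le a\sqrt{\log n}$.** Now $\kappa=k$, and we use the notation of Section A.5. By Lemma A.1 and (A.8),
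$$
\mathsf d_{2k}\le\rho^{-1/3}h=\sigma^2\rho^{2k-2}.
$$
Hence $\Psi_{2k-2}\le\epsilon$: this is trivial for $k=1$, and otherwise follows from (A.2) with $x=1$ and $s=2k-2$. There are three possibilities.

(i) *$\nu^\star$ is not resolved.* This includes every $\nu^\star$ with fewer than $k$ atoms. Then $k\ge2$, and $\nu^\star(P_i^2)<b/\rho=k!\rho^{2k-2}$ for some $i$. By (A.1), $(\nu+\nu^\star)(P_i^2)\le C^kk!\rho^{2k-2}$. Since $k!\le k^{k-1}$, Lemma A.2(a) with $q=P_i^2$ gives $W_1\le C\epsilon$.

(ii) *$\nu^\star$ is resolved and $D>\sigma$.* Then $k\ge2$ and $\mathsf d_{2k}/D^2\le\rho^{2k-2}$. Lemma A.2(c) gives $W_1\le C\epsilon$.

(iii) *$\nu^\star$ is resolved and $D\le\sigma$.* For $\nu\in\mathcal G_z$, Lemma A.2(b) gives
$$
W_1\le C\epsilon+Ck^{-1/2}(z\sqrt k\,h)^{\frac1{2k-1}}+Ck^{-1}(3z\,k!\,h)^{\frac1{2k-1}}\le C_3z^{\frac1{2k-1}}\epsilon .
$$
For $M\ge C_3$, take $z=(M/C_3)^{2k-1}\ge(M/C_3)^k$. By Proposition A.7 and (A.8), the expected posterior mass of $\{\mathsf H\le\ell h,\ W_1>M\epsilon\}$ is at most
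$$
C^k(C_3/M)^{k/6}+C^k\rho^{1/12}\le(M_0/M)^{k/6}+\rho^{1/24}.
$$

In Case 1, (i) and (ii), the set $\{\mathsf H\le\ell h,\ W_1>M\epsilon\}$ is empty once $M_0$ is large. In (iii) we have $\rho\le e^{-\sqrt{\log n}/4}$. This proves the theorem. $\square$

### A.7. Proof of Theorem 2.2

Here $K$ denotes constants that may also depend on $k,\gamma,\omega$. Put $m=k-k_0+1$, $\epsilon=h^{1/(2m-1)}$ and $T=1/\epsilon$. We keep the notation of Section A.5, so $\rho\ge\epsilon$. Each block has at most $m$ indices. As before, we restrict to $\mathsf H\le\ell h$, which gives $\mathsf d_{2k}\le h/\rho$.

We first localize (A.3). Let $r\ge2$. Suppose that $\mathcal Y$ has between $2$ and $2k+1$ nodes, with at most $r$ of them in any interval of length $\gamma/8$. Then
$$
|f_T[\mathcal Y]|\le KT^{r-2}. \tag{A.19}
$$
If $\mathcal Y$ has at most $r$ nodes, this follows from (A.3). Otherwise its extreme nodes are more than $\gamma/8$ apart, and the claim follows by induction from (A.4).

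*Suppose that $\nu^\star$ is not resolved.* Then $k\ge2$, and $w_iP_i(\theta_i)^2<k!\rho^{2k-2}$ for some $i$. If $\{i\}$ were a block, the left side would be at least $\omega\gamma^{2k-2}$, which is impossible for large $n$. So $m\ge2$, and deleting $i$ leaves $k_0$ nonempty blocks, each with at most $m-1$ indices.

Use (A.5) with $q=P_i^2$, for which $(\nu+\nu^\star)(q)\le Kh/\rho$. All the divided differences involved satisfy (A.19) with $r=2m-1$. Hence
$$
W_1\le C/T+KT^{2m-3}h/\rho\le K\epsilon .
$$

*Suppose that $\nu^\star$ is resolved and $\nu\in\mathcal G_z$.* The ordered roots of an admissible polynomial of degree $k$ are uniformly continuous functions of its coefficients. Since $\|Q-P\|\le\sigma\to0$, the $j$th root of $Q$ is within $\gamma/8$ of $\theta_j$ for all large $n$. Assign this root to the block of $j$. Among the roots $\mathcal Y$ of $PQ$, each block then has at most $2m$ nodes, and nodes of different blocks are at least $3\gamma/4$ apart.

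Use (A.5) with $q=PQ$, and write the remainder as in (A.6), with $\theta_i$ the true atom nearest to $\theta$. If $\theta$ is within $\gamma/8$ of a node, then $\theta_i$ belongs to the block of that node. So replacing $\theta_i$ by $\theta$ still leaves at most $2m$ nodes in any interval of length $\gamma/8$. By (A.19) with $r=2m$ and the definition of $\mathcal G_z$,
$$
W_1\le C/T+KT^{2m-2}\{\mathsf d_{2k}+\nu(|Q|\bar P)\}\le Kz\epsilon .
$$

Take $z=M_n/K$. By Lemma A.4 and Proposition A.7, for all large $n$ the expected posterior probability in the theorem is at most $1/n+K(M_n^{-1/6}+\rho^{1/12})$, uniformly over the class. This tends to zero. $\square$
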